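\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\bHam}{\overline{\mathrm{Ham}}}
\newcommand{\CF}{\mathrm{CF}}
\newcommand{\HF}{\mathrm{HF}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ques}[thm]{Question}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exm}[thm]{Example}

\begin{document}

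\title[Quasimorphisms on Hamiltonian homeomorphisms]{Quasimorphisms on Hamiltonian homeomorphisms of projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every $n\ge 2$ the Hamiltonian group of $\CP^n$ carries uncountably many linearly independent homogeneous quasimorphisms which are both $C^0$-continuous and Lipschitz for Hofer's metric. This answers the question of Entov, Polterovich and Py for all complex projective spaces, the case $n=1$ being known. It follows that the group of Hamiltonian homeomorphisms of $\CP^n$ is not uniformly perfect. We also answer a question of Le Roux for $\CP^n$: the complement of every Hofer ball contains a $C^0$-ball of a fixed radius. The quasimorphisms are differences of Sun's $2$-adic Calabi quasimorphisms. Finally, we relate a limiting case, which we leave open, to the simplicity problem in higher dimensions.
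\end{abstract}

\maketitle
{\noindent \textbf{Mathematics Subject Classification:} 53D40; 57S05; 20F65.}

\section{Introduction}

This paper concerns the large scale invariants of Hamiltonian diffeomorphisms that survive under uniform limits.

Let $(M,\omega)$ be a closed symplectic manifold. The group $\Ham(M)$ has two natural metrics. The first is Hofer's metric, given by the norm
$$\|\phi\|=\inf\Big\{\int_0^1\osc H_t\,dt\ \Big|\ \phi_H^1=\phi\Big\},\qquad \osc=\max-\min .$$
The second is the $C^0$-metric $d(\phi,\psi)=\max_{x}\dist(\phi(x),\psi(x))$, taken with respect to a fixed Riemannian metric. Neither controls the other. The $C^0$-closure of $\Ham(M)$ in the homeomorphism group of $M$ is the group $\bHam(M)$ of \emph{Hamiltonian homeomorphisms}.

\begin{defi}
A function $\nu$ on a group is a \emph{homogeneous quasimorphism} if $\nu(f^k)=k\nu(f)$ for all $k\in\Z$ and its \emph{defect} $\sup_{f,g}|\nu(fg)-\nu(f)-\nu(g)|$ is finite.
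\end{defi}

Entov, Polterovich and Py \cite{EPP} asked whether $\Ham(S^2)$ has a nonzero homogeneous quasimorphism with the following two properties:
\begin{enumerate}
\item[(a)] it is continuous in the $C^0$-topology;
\item[(b)] it is Lipschitz with respect to Hofer's metric.
\end{enumerate}
Kawamoto \cite{Ka1} took up the same question for closed manifolds of higher dimension.

To see the difficulty, consider the quasimorphism of Entov and Polterovich \cite{EP} on $\Ham(S^2)$. It satisfies (b). On maps supported in a small disk it agrees with the Calabi homomorphism, which is unbounded there, so it violates (a). One therefore looks for two such \emph{Calabi quasimorphisms} and tries to show that their difference is continuous. For $S^2=\CP^1$ this was achieved by Cristofaro-Gardiner, Humili\`ere, Mak, Seyfaddini and Smith \cite{CGHMSS}, who found an infinite dimensional space of solutions; see also Polterovich and Shelukhin \cite{PS}. Their construction uses links of circles on a surface.

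Our aim is to obtain the same conclusion for every complex projective space. From now on $\CP^n$ carries the Fubini--Study form for which a line has area one.

\begin{thm}\label{thm:main}
Let $n\ge2$. There is an uncountable linearly independent family of $C^0$-continuous homogeneous quasimorphisms on $\bHam(\CP^n)$, each of defect at most $2$, whose restrictions to $\Ham(\CP^n)$ are $1$-Lipschitz with respect to Hofer's metric.
\end{thm}

To our knowledge, no nonzero homogeneous quasimorphism with property (a) was known on $\Ham(\CP^n)$ for any $n\ge 2$. The closest earlier results are due to Kawamoto \cite{Ka1,Ka2}, who treated quadrics and some del Pezzo surfaces by subtracting the quasimorphisms of two field summands of quantum cohomology. That method does not apply to $\CP^n$, whose graded quantum cohomology has only one summand over every ground field.

Distinct Calabi quasimorphisms on $\Ham(\CP^n)$ come instead from varying the coefficients. Kawamoto and Shelukhin \cite{KaS} showed that those defined over $\C$ and over $\F_2$ differ. Recently Sun \cite{Sun} joined them by a family $\mu_\eta$, $0\le\eta\le\infty$, obtained by adding $\eta$ times the $2$-adic valuation to the action filtration, and he extracted from it an uncountable independent family. Here $\mu_0$ is the quasimorphism over $\C$ and $\mu_\infty$ the one over $\F_2$. Each $\mu_\eta$ is $C^0$-discontinuous. We take their construction and their independence from \cite{Sun}. What we prove is that
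\begin{equation}\label{e:nu}
\nu_\eta=\mu_\eta-\mu_\infty
\end{equation}
is $C^0$-continuous for every $\eta>0$. The reason is that a $C^0$-small map has only short finite bars in its mod $2$ Floer barcode, and a weight $\eta$ exceeding the length of all these bars has the same effect as the weight $\infty$.

\subsection{Commutators and small generators}
We first draw the consequences for the group of Hamiltonian homeomorphisms. For $v\in\R^m$ we write $|v|=\max_i|v_i|$.

\begin{thm}\label{thm:word}
Let $n\ge 2$. There is $\delta>0$ such that for every $m\ge1$ one can find a homomorphism $\Psi:\R^m\to\Ham(\CP^n)$ with the following properties.
\begin{enumerate}
\item If $\Psi(v)$ is a product of $r$ commutators in $\bHam(\CP^n)$, then $r\ge|v|/4$.
\item If $\Psi(v)$ is a product of $r$ elements $f\in\bHam(\CP^n)$ with $d(f,\id)<\delta$, then $r\ge|v|/3$.
\end{enumerate}
In particular, $\bHam(\CP^n)$ is not uniformly perfect.
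\end{thm}

The group $\bHam(\CP^n)$ is connected, so the $\delta$-ball generates it. By (2), the resulting word metric contains quasi-isometric copies of $\Z^m$ for all $m$, although the $C^0$-diameter of the group is finite.

\subsection{Robust lower bounds for Hofer's norm}
Le Roux \cite{LR} asked whether the set $\{\phi\ |\ \|\phi\|>A\}$ has nonempty $C^0$-interior for every $A$. In higher dimensions, positive answers were given by Buhovsky, Humili\`ere and Seyfaddini \cite{BHS} for symplectically aspherical manifolds with unbounded spectral norm, and by Kawamoto \cite{Ka1} for the quadrics of complex dimension two and four. On $\CP^n$ the spectral norm over any field is bounded \cite{EP}. Nevertheless the answer is positive, with a radius that does not depend on $A$.

\begin{thm}\label{thm:leroux}
The number $\delta$ and the homomorphisms $\Psi$ of Theorem \ref{thm:word} can be chosen so that every $\psi\in\Ham(\CP^n)$ with $d(\psi,\Psi(v))<\delta$ satisfies $\|\psi\|\ge|v|-3$.
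\end{thm}

If the radius is allowed to shrink, there is no loss, and the weight $\eta=0$ can be included.

\begin{thm}\label{thm:lsc}
Let $n\ge2$ and let $\phi_j\to\phi$ in the $C^0$-topology, with $\phi_j,\phi\in\Ham(\CP^n)$. Then
$$\liminf_{j\to\infty}\|\phi_j\|\ge|\mu_\eta(\phi)-\mu_{\eta'}(\phi)|\quad\text{for all }\eta,\eta'\in[0,\infty].$$
\end{thm}

This bound is sharp for the twists around $\RP^2\subset\CP^2$ described in Example \ref{ex:twist}, so Hofer's norm is $C^0$-lower semicontinuous at these maps.

\subsection{Speculations on simplicity}
Our modulus of continuity for $\nu_\eta$ degenerates as $\eta\to0$, and we do not settle the limiting case.

\begin{ques}\label{q:zero}
Is $\nu_0=\mu_0-\mu_\infty$ continuous in the $C^0$-topology?
\end{ques}

We show in Proposition \ref{prop:simple} that a negative answer would imply that $\bHam(\CP^n)$ is not simple. For $n=1$, non-simplicity is a theorem of Cristofaro-Gardiner, Humili\`ere and Seyfaddini \cite{CGHS}.

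\subsection{Organization of the paper}
Section \ref{sec:pre} recalls the boundary depth and Sun's invariants. In Section \ref{sec:cont} we state two lemmas and deduce Theorem \ref{thm:main} from them. Section \ref{sec:large} contains the proofs of Theorems \ref{thm:word}--\ref{thm:lsc}. The two lemmas are proved in Sections \ref{sec:depth} and \ref{sec:compare}, and Question \ref{q:zero} is discussed in Section \ref{sec:spec}. Appendix \ref{apd:qm} gives the continuity criterion for quasimorphisms that we use.

\section{Preliminaries}\label{sec:pre}
We now fix notation and state the results that we quote. Let $M=\CP^n$ with $n\ge2$, and put $G=\Ham(M)$ and $\overline G=\bHam(M)$. Let $\widetilde G$ be the universal cover of $G$, and let
$$U_\delta=\{f\in\overline G\ |\ d(f,\id)<\delta\}.$$
The metric $d$ is right-invariant, so $d(f^{-1},\id)=d(f,\id)$. We write $\Z_2$ and $\Q_2$ for the $2$-adic integers and numbers, $\ord$ for the $2$-adic valuation, and $\F_2$ for the field with two elements.

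\subsection{The Floer complex and its boundary depth}
We follow the cohomological conventions of \cite{Sun}. For a nondegenerate Hamiltonian $H$ and a commutative ring $R$, the Floer complex $\CF^*(H;R)$ is freely generated by the capped one-periodic orbits, and there are finitely many of them in each degree. The differential $\partial$ has integer coefficients and does not decrease the action $\cA$. The Piunikhin--Salamon--Schwarz isomorphism, which commutes with change of coefficients, gives
\begin{equation}\label{e:pss}
\HF^k(H;R)\cong R\ \text{ for even }k,\qquad \HF^k(H;R)=0\ \text{ for odd }k.
\end{equation}
We fix an integral cocycle $e$ of degree $0$ representing the unit. Its class generates $\HF^0(H;R)$ for every $R$. The \emph{level} of a cochain is
$$\ell\Big(\sum c_xx\Big)=\min\{\cA(x)\ |\ c_x\ne0\},\qquad \ell(0)=+\infty.$$

\begin{defi}[Boundary depth]
The \emph{boundary depth} $\beta(H)$ is the least $b\ge0$ such that every homogeneous coboundary $w\in\CF^*(H;\F_2)$ has a primitive $v$ with $\ell(v)\ge\ell(w)-b$.
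\end{defi}

The same definition applies on the monotone manifold $M\times M$.

\begin{thm}[{Usher \cite[Theorem 1.4]{Us}}]\label{thm:usher}
On $M$ and on $M\times M$, the boundary depth depends only on the time-one map, and it extends to all Hamiltonian diffeomorphisms so that
$$|\beta(\phi)-\beta(\psi)|\le\|\phi\psi^{-1}\|.$$
Moreover, $\beta(\phi\times\psi)\ge\max\{\beta(\phi),\beta(\psi)\}$ for all $\phi,\psi\in G$.
\end{thm}

\subsection{The $2$-adic spectral invariants}

\begin{defi}[Sun \cite{Sun}]
For $0\le\eta<\infty$ and a cochain with coefficients in $\Q_2$, put
$$\ell_\eta\Big(\sum c_xx\Big)=\min\{\cA(x)+\eta\ord c_x\ |\ c_x\ne0\}.$$
The spectral invariants of the unit are
\begin{align*}
s_\eta(H)&=\sup\{\ell_\eta(z)\ |\ z\in e+\partial\,\CF^{-1}(H;\Q_2)\},\\
s_\infty(H)&=\max\{\ell(u)\ |\ u\in e+\partial\,\CF^{-1}(H;\F_2)\}.
\end{align*}
\end{defi}

\begin{thm}[{Sun \cite[Theorems 1.1, 1.2, 2.4 and Section 3]{Sun}}]\label{thm:sun}
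For $\eta\in[0,\infty]$ the following hold.
\begin{enumerate}
\item The function $s_\eta$ extends to all Hamiltonians, and
$$\int_0^1\min(H_t-K_t)\,dt\le s_\eta(H)-s_\eta(K)\le\int_0^1\max(H_t-K_t)\,dt.$$
If $H$ has mean zero, $s_\eta(H)$ depends only on the element $g\in\widetilde G$ that $H$ generates, and is denoted by $s_\eta(g)$.
\item For fixed $H$, the number $s_\eta(H)$ is continuous in $\eta$, and it equals $s_\infty(H)$ for $\eta\ge n/(n+1)$.
\item The limit $\mu_\eta(g)=-\lim_{k\to\infty}s_\eta(g^k)/k$ satisfies
\begin{equation}\label{e:close}
s_\eta(g)\le-\mu_\eta(g)\le s_\eta(g)+1,
\end{equation}
and it descends to a homogeneous quasimorphism on $G$ of defect at most $1$.
\item Among the $\mu_\eta$ there is a family $\sigma_t=\mu_{\eta_t}$, $t\in[0,1]$, with $\sigma_0=\mu_\infty$ and $\sigma_1=\mu_0$, which has the following property. For any distinct $t_0,\dots,t_m$ there is a homomorphism $\Psi:\R^{m+1}\to G$ with $\sigma_{t_i}(\Psi(v_0,\dots,v_m))=v_i$ for all $i$.
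\end{enumerate}
\end{thm}

Applying \eqref{e:close} to $g^k$ shows that the limit in (3) is uniform in $\eta$. Hence, by (2),
\begin{equation}\label{e:conteta}
\eta\mapsto\mu_\eta(\phi)\ \text{ is continuous for every }\phi\in G.
\end{equation}

\section{Continuity of the quasimorphisms}\label{sec:cont}
Here we prove Theorem \ref{thm:main}. As in \cite{Ka1}, the plan is to bound a difference of two quasimorphisms near the identity and to apply Shtern's criterion. Our two quasimorphisms are defined over different fields, and the next two lemmas serve to compare them.

\begin{lem}\label{lem:depth}
There are $\delta_0,C>0$ such that every nondegenerate $\phi\in G\cap U_{\delta_0}$ satisfies $\beta(\phi)\le C\,d(\phi,\id)$.
\end{lem}

\begin{lem}\label{lem:compare}
If $H$ is nondegenerate and $\beta(H)\le\eta<\infty$, then $s_\eta(H)=s_\infty(H)$.
\end{lem}

Their proofs are deferred to Sections \ref{sec:depth} and \ref{sec:compare}. For $\eta>0$ put $\delta(\eta)=\min\{\delta_0,\eta/C\}$, a nondecreasing function of $\eta$.

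\begin{prop}\label{prop:cont}
For every $\eta>0$, the function $\nu_\eta$ of \eqref{e:nu} extends to a continuous homogeneous quasimorphism on $\overline G$ of defect at most $2$, and
\begin{equation}\label{e:bound}
|\nu_\eta|\le1\quad\text{on }U_{\delta(\eta)}.
\end{equation}
\end{prop}

\begin{proof}
We may assume $\eta<\infty$. By Theorem \ref{thm:sun}(3), $\nu_\eta$ is a homogeneous quasimorphism on $G$ of defect at most $2$. Let $\phi\in G\cap U_{\delta(\eta)}$ be generated by a Hamiltonian $H$ of mean zero. The path $\phi^t_H$ is not required to stay near the identity.

Choose nondegenerate Hamiltonians $H_j$ converging to $H$ in $C^\infty$. For large $j$ their time-one maps lie in $U_{\delta(\eta)}$, so $\beta(H_j)\le\eta$ by Lemma \ref{lem:depth}. Lemma \ref{lem:compare} gives $s_\eta(H_j)=s_\infty(H_j)$, and Theorem \ref{thm:sun}(1) gives $s_\eta(H)=s_\infty(H)$ in the limit. By \eqref{e:close}, both $-\mu_\eta(\phi)$ and $-\mu_\infty(\phi)$ lie in the interval $[s_\infty(H),s_\infty(H)+1]$. Thus $|\nu_\eta(\phi)|\le1$.

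Lemma \ref{lem:shtern} now provides the continuous extension. The bound \eqref{e:bound} follows because $G\cap U_{\delta(\eta)}$ is dense in $U_{\delta(\eta)}$.
\end{proof}

\begin{lem}\label{lem:lip}
For all $\eta,\eta'\in[0,\infty]$, the difference $\mu_\eta-\mu_{\eta'}$ is $1$-Lipschitz on $G$ with respect to Hofer's metric.
\end{lem}

\begin{proof}
Put $D=s_\eta-s_{\eta'}$. By Theorem \ref{thm:sun}(1),
$$|D(H)-D(K)|\le\int_0^1\osc(H_t-K_t)\,dt.$$
If $H$ generates $g$ and $K$ generates $g^{-1}g'$, then $H_t+K_t\circ(\phi_H^t)^{-1}$ generates $g'$. So $D$ is $1$-Lipschitz for Hofer's pseudometric on $\widetilde G$. This pseudometric is bi-invariant, hence the distance from $g^k$ to $g'^k$ is at most $k$ times the distance from $g$ to $g'$. It follows that $\mu_\eta-\mu_{\eta'}$, which is $-\lim D(g^k)/k$, is $1$-Lipschitz on $\widetilde G$. Taking the infimum over lifts gives the claim on $G$.
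\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:sun}(4), the $\sigma_t$ are linearly independent. In particular $\sigma_t\ne\sigma_1=\mu_0$ for $t<1$, which forces $\eta_t>0$. The quasimorphisms
$$\nu_{\eta_t}=\sigma_t-\sigma_0,\qquad 0<t<1,$$
are therefore linearly independent, and by Proposition \ref{prop:cont} and Lemma \ref{lem:lip} they have all the required properties.
\end{proof}

\section{The large scale geometry of Hamiltonian homeomorphisms}\label{sec:large}

\subsection{Proofs of Theorems \ref{thm:word} and \ref{thm:leroux}}
The interval $(0,1)$ is uncountable and $\eta_t>0$ on it. So there is $\eta_*>0$ for which $T=\{t\in(0,1)\ |\ \eta_t\ge\eta_*\}$ is infinite. Put $\delta=\delta(\eta_*)$.

Given $m$, pick distinct $t_1,\dots,t_m\in T$ and let $t_0=0$. Restrict the homomorphism of Theorem \ref{thm:sun}(4) to the subspace $v_0=0$, and call the result $\Psi:\R^m\to G$. The quasimorphisms $q_i=\nu_{\eta_{t_i}}$ on $\overline G$ have defect at most $2$, and
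$$q_i(\Psi(v))=v_i,\qquad |q_i|\le1\ \text{ on }U_\delta.$$

\begin{proof}[Proof of Theorem \ref{thm:word}]
A homogeneous quasimorphism is invariant under conjugation. Writing a commutator as $(fgf^{-1})g^{-1}$, we see that $|q_i|\le2$ on it. On a product of $r\ge1$ commutators we then have $|q_i|\le2r+2(r-1)\le4r$. On a product of $r\ge 1$ elements of $U_\delta$ we have $|q_i|\le r+2(r-1)\le3r$. Choosing $i$ with $|v_i|=|v|$ proves (1) and (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:leroux}]
By right-invariance, $\psi\Psi(v)^{-1}\in U_\delta$. Hence $|q_i(\psi)-v_i|\le1+2$. Lemma \ref{lem:lip} gives $\|\psi\|\ge|q_i(\psi)|\ge|v_i|-3$ for every $i$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lsc}}

\begin{proof}[Proof of Theorem \ref{thm:lsc}]
Suppose first that $\eta,\eta'>0$. Then $q=\mu_\eta-\mu_{\eta'}=\nu_\eta-\nu_{\eta'}$ is $C^0$-continuous by Proposition \ref{prop:cont}. By Lemma \ref{lem:lip},
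$$\liminf_{j\to\infty}\|\phi_j\|\ge\lim_{j\to\infty}|q(\phi_j)|=|q(\phi)|.$$
The left side does not depend on the weights, so by \eqref{e:conteta} the inequality persists when one of them tends to $0$.
\end{proof}

\begin{exm}[Twists around $\RP^2$]\label{ex:twist}
Let $n=2$. By \cite[Theorem 1.3]{Sun}, see also \cite{KaS}, there is a Lagrangian torus $L$ disjoint from $\RP^2$ such that for every $F\in C^\infty(\CP^2)$ with mean $\langle F\rangle$,
$$\langle F\rangle-\mu_\infty(\phi^1_F)\in\big[\min_{\RP^2}F,\max_{\RP^2}F\big],\qquad \langle F\rangle-\mu_0(\phi^1_F)\in\big[\min_LF,\max_LF\big].$$
Take a Weinstein neighborhood of $\RP^2$ that misses $L$. Let $F$ be supported in it, depend only on the length of the covector, take values in $[0,A]$, and equal $A$ near the zero section. Then $\mu_0(\phi_F^1)-\mu_\infty(\phi_F^1)=A=\osc F$. Therefore $\|\phi_F^1\|=A$, and $\liminf\|\phi_j\|\ge A$ for every sequence $\phi_j\in G$ converging uniformly to $\phi_F^1$.
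\end{exm}

\section{Boundary depth of $C^0$-small maps}\label{sec:depth}
This section proves Lemma \ref{lem:depth}. That $\beta$ is $C^0$-continuous on $\Ham(\CP^n)$ goes back to Shelukhin \cite{Sh}. We include a direct proof of the estimate that we need. It combines the passage to $\phi\times\phi^{-1}$, due to Buhovsky, Humili\`ere and Seyfaddini \cite{BHS}, with Seyfaddini's use of a small Morse function \cite{Se}.

\begin{proof}[Proof of Lemma \ref{lem:depth}]
Give $X=M\times M$ the maximum of the distances on the two factors. We first make two choices that do not depend on $\phi$.

Take a Darboux chart on $M$ and the product chart on $X$. In it the swap $(x,y)\mapsto(y,x)$ is the time-one map of $\frac\pi4|x-y|^2$, whose flow is unitary. Cutting this function off outside a ball, we get $R\in C^\infty(X)$ whose time-one map $\rho$ equals the swap on $B\times B$ for some small open ball $B\subset M$. Fix a smaller open ball $B'$ with closure in $B$, and put $V=B'\times B'$.

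Next, choose a Morse function $F$ on $X$ with exactly $(n+1)^2$ critical points. After composing it with a diffeomorphism, we may assume that they all lie in $V$. Its Hamiltonian vector field has no zero on the compact set $X\setminus V$. So there are $\kappa,t_0>0$ such that
\begin{equation}\label{e:shift}
\dist(\phi_F^{-t}(z),z)\ge\kappa t\quad\text{for }z\notin V,\ 0<t\le t_0.
\end{equation}
Decreasing $t_0$, we may assume that for $0<t\le t_0$ the fixed points of $\phi_F^t$ are the critical points of $F$, and that they are nondegenerate.

Put $C_1=2+\Lip(\rho)$. Choose $\delta_0$ so that $2C_1\delta_0\le\kappa t_0$ and the $\delta_0$-neighborhood of $B'$ lies in $B$.

Now let $\phi$ be nondegenerate with $\epsilon=d(\phi,\id)<\delta_0$. Note that $\epsilon>0$. Set
$$\Phi=\phi\times\id,\qquad \Gamma=\Phi\rho\Phi^{-1}\rho^{-1},\qquad \Theta=\Gamma^{-1}\circ(\phi\times\phi^{-1}).$$
For $(x,y)\in V$, the four factors of $\Gamma$ act in turn by
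$$(x,y)\mapsto(y,x)\mapsto(\phi^{-1}y,x)\mapsto(x,\phi^{-1}y)\mapsto(\phi x,\phi^{-1}y).$$
Hence $\Theta$ is the identity on $V$. The map $\rho\Phi^{-1}\rho^{-1}$ moves points by at most $\Lip(\rho)\epsilon$, so $d(\Theta,\id)\le C_1\epsilon$. Since $\Phi\rho\Phi^{-1}$ is generated by $R\circ\Phi^{-1}$, we also have
$$\|\Gamma\|\le\osc(R\circ\Phi^{-1}-R)\le2\Lip(R)\,\epsilon.$$

Put $t=2C_1\epsilon/\kappa$ and $\Xi=\phi_F^t\circ\Theta$. A fixed point $z$ of $\Xi$ satisfies $\Theta(z)=\phi_F^{-t}(z)$, and by \eqref{e:shift} this is impossible outside $V$. On $V$ we have $\Xi=\phi_F^t$. So $\Xi$ is nondegenerate and has exactly $(n+1)^2$ fixed points. This number is the total Betti number of $X$. The mod $2$ Floer differential of $\Xi$ therefore vanishes, and $\beta(\Xi)=0$. By Theorem \ref{thm:usher},
\begin{align*}
\beta(\phi)\le\beta(\phi\times\phi^{-1})&\le\|\phi_F^t\,\Gamma^{-1}\|\\
&\le\Big(\frac{2C_1\osc F}{\kappa}+2\Lip(R)\Big)\epsilon.\qedhere
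\end{align*}
\end{proof}

\section{The $2$-adic and the mod $2$ spectral invariants}\label{sec:compare}
It remains to prove Lemma \ref{lem:compare}. The lifting procedure below is Sun's. In \cite[Section 2.2]{Sun} it is run with the universal bound $\beta\le n/(n+1)$, and it gives the last assertion of Theorem \ref{thm:sun}(2). We run it with the boundary depth of the individual Hamiltonian, which is what gives information at small weights.

\subsection{Lifting cocycles}
Let $(C,\partial)$ be a cochain complex of finitely generated free $\Z_2$-modules. Suppose that it has a basis with an action function which $\partial$ does not decrease. Define $\ell$ and $\ell_\eta$ as in Section \ref{sec:pre}, and write $\overline C=C/2C$.

\begin{lem}\label{lem:lift}
Suppose that every cocycle $w\in\overline C^1$ has a primitive of level at least $\ell(w)-\eta$. Then every nonzero cocycle $u\in\overline C^0$ lifts to a cocycle $z\in C^0$ with $\ell_\eta(z)\ge\ell(u)$.
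\end{lem}

\begin{proof}
We construct $v_0,v_1,\ldots\in C^0$, with $v_0$ a lift of $u$, so that the sums $z_k=\sum_{j\le k}2^jv_j$ satisfy
$$\ell(v_k)\ge\ell(u)-k\eta,\qquad \partial z_k\in2^{k+1}C^1.$$
Let $v_0$ be the lift of $u$ with coefficients in $\{0,1\}$. Given $z_k$, write $\partial z_k=2^{k+1}w$. Then $\partial w=0$ because $C$ is torsion-free, and $\ell(w)\ge\ell(z_k)\ge\ell(u)-k\eta$. Reduction mod $2$ does not lower the level. So the reduction of $w$ has a primitive of level at least $\ell(u)-(k+1)\eta$. Let $v_{k+1}$ be its lift with coefficients in $\{0,1\}$. Then $\partial z_{k+1}=2^{k+1}(w+\partial v_{k+1})\in2^{k+2}C^1$, which completes the induction.

The $z_k$ converge $2$-adically to a cocycle $z$ lifting $u$. Each term $2^jv_j$ lies in the closed subgroup $\{\ell_\eta\ge\ell(u)\}$ of $C^0$, and hence so does $z$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:compare}}

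\begin{proof}[Proof of Lemma \ref{lem:compare}]
Let $C=\CF^*(H;\Z_2)$ and $s=s_\infty(H)$. For $a\in\R$, let $\overline C^k_{>a}$ be the span of the generators of degree $k$ and action greater than $a$.

\smallskip
\noindent\emph{The inequality $s_\eta(H)\ge s$.} By \eqref{e:pss}, every cocycle in $\overline C^1$ is a coboundary. Since $\beta(H)\le\eta$, Lemma \ref{lem:lift} applies to $C$. Lift a mod $2$ representative of the unit of level $s$ to a cocycle $z$ with $\ell_\eta(z)\ge s$. We have $[z]=c[e]$ for some $c\in\Z_2$, and reduction mod $2$ shows that $\ord c=0$. So $c^{-1}z$ represents the unit, and $\ell_\eta(c^{-1}z)\ge s$.

\smallskip
\noindent\emph{The inequality $s_\eta(H)\le s$.} We apply Lemma \ref{lem:lift} to the dual complex $E^k=\mathrm{Hom}(C^{-k},\Z_2)$, with differential $\lambda\mapsto\lambda\circ\partial$. The generator dual to $x$ is given the action $-\cA(x)$, so this differential does not decrease the action. An element of $\overline E^{k}$ has level at least $-a$ exactly when it vanishes on $\overline C^{-k}_{>a}$.

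We check the hypothesis of the lemma. Let $w\in\overline E^1$ be a nonzero cocycle, of level $-a$. Since $\HF^{-1}(H;\F_2)=0$, we can write $w=\theta\circ\partial$ with $\theta\in\overline E^0$. By the definition of the boundary depth,
$$\partial\overline C^{-1}\cap\overline C^0_{>a+\eta}\subset\partial\big(\overline C^{-1}_{>a}\big),$$
and $\theta$ vanishes on the right side. So there is a linear functional on $\overline C^0$ which equals $\theta$ on $\partial\overline C^{-1}$ and vanishes on $\overline C^0_{>a+\eta}$. It is a primitive of $w$ of level at least $-a-\eta$, as required.

By the definition of $s$, the reduction of $e$ does not lie in $\partial\overline C^{-1}+\overline C^0_{>s}$. Choose a linear functional that vanishes on this subspace and takes the value $1$ on $e$. It is a cocycle in $\overline E^0$ of level at least $-s$. Lemma \ref{lem:lift} lifts it to $\lambda\in E^0$ with
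$$\lambda\circ\partial=0,\qquad \ord\lambda(e)=0,\qquad \eta\ord\lambda(x)\ge\cA(x)-s,$$
the last inequality holding for every generator $x$ with $\lambda(x)\neq0$.

Let $z=\sum c_xx$ be any representative of the unit over $\Q_2$. Then $\lambda(z)=\lambda(e)$ has valuation $0$. So there is a generator $x$ with $c_x\lambda(x)\ne0$ and $\ord c_x+\ord\lambda(x)\le0$. For this $x$,
$$\ell_\eta(z)\le\cA(x)+\eta\ord c_x\le\cA(x)-\eta\ord\lambda(x)\le s.$$
Taking the supremum over $z$ finishes the proof.
\end{proof}

\section{Speculations on the weight zero}\label{sec:spec}
We end by explaining why Question \ref{q:zero} is beyond our method, and why it matters.

\subsection{Short bars do not control the weight zero}
Fix $k\ge1$ and $\epsilon>0$. Consider the complex over $\Z$ with generators $x_0,\dots,x_k$ in degree $0$ and $y_1,\dots,y_k$ in degree $-1$, where
$$\partial y_j=x_j-2x_{j-1},\qquad \cA(x_j)=j\epsilon,\qquad \cA(y_j)=(j-1)\epsilon.$$
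Its cohomology is generated by $e=x_0$. Its mod $2$ boundary depth is $\epsilon$, and $s_\infty=0$. Over $\Q_2$ the class of $e$ is also represented by $2^{-k}x_k$, so $s_\eta\ge k(\epsilon-\eta)$. Thus, at the level of algebra, the threshold in Lemma \ref{lem:compare} is sharp, and below it $s_\eta-s_\infty$ admits no bound in terms of the boundary depth. We do not know whether $C^0$-small Hamiltonian diffeomorphisms can produce such chains with $k\epsilon$ large.

\subsection{A normal subgroup}

\begin{prop}\label{prop:simple}
The set
$$N=\Big\{f\in\overline G\ \Big|\ \sup_{\eta>0}|\nu_\eta(f)|<\infty\Big\}$$
is a normal subgroup of $\overline G$ containing $G$. If $\nu_0$ is not $C^0$-continuous on $G$, then $N\ne\overline G$, and so $\overline G$ is not simple.
\end{prop}

\begin{proof}
The $\nu_\eta$ are odd, invariant under conjugation and of defect at most $2$, so $N$ is a normal subgroup. It contains $G$ by Lemma \ref{lem:lip}.

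Suppose that $N=\overline G$. By Proposition \ref{prop:cont}, the sets $N_k=\{f\ |\ \sup_{\eta>0}|\nu_\eta(f)|\le k\}$ are closed. They cover $\overline G$, which is a closed subgroup of the Polish group of homeomorphisms of $M$. By Baire's theorem some $N_k$ has an interior point. Then $N_{2k+2}\supset N_kN_k^{-1}$ is a neighborhood of the identity. By \eqref{e:conteta}, we have $|\nu_0|\le2k+2$ on $G\cap N_{2k+2}$. Lemma \ref{lem:shtern} shows that $\nu_0$ is continuous.
\end{proof}

\appendix

\section{Quasimorphisms on topological groups}\label{apd:qm}
The following criterion is due to Shtern \cite{Sht}; for the extension to the closure, see \cite{EPP}.

\begin{lem}\label{lem:shtern}
Let $G$ be a dense subgroup of a topological group $\overline G$, and let $\nu$ be a homogeneous quasimorphism on $G$ of defect $D$. Suppose that $|\nu|\le A$ on $G\cap U$ for some neighborhood $U$ of the identity in $\overline G$. Then $\nu$ extends to a continuous homogeneous quasimorphism on $\overline G$ of defect $D$.
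\end{lem}

\begin{proof}
Fix $f\in\overline G$ and $k\ge1$. The map $(g,h)\mapsto g^{-k}h^k$ is continuous and sends $(f,f)$ to the identity. So $f$ has a neighborhood $W$ such that $g^{-k}h^k\in U$ for all $g,h\in W$. For $g,h\in G\cap W$ we get
$$k\,|\nu(h)-\nu(g)|=|\nu(g^{-k})+\nu(h^k)|\le A+D.$$
Thus the oscillation of $\nu$ on $G\cap W$ is at most $(A+D)/k$. Since $k$ is arbitrary, $\nu(g)$ has a limit as $g\to f$ in $G$, and these limits define a continuous extension. Homogeneity and the bound on the defect pass to the limit.
\end{proof}

\end{document}
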